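# A FOURIER RESTRICTION THEOREM FOR REAL-ANALYTIC SURFACES IN THREE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buschenhenke, Müller and Vargas found the sharp $L^s\to L^p$ extension estimates with $p>10/3$ for convex graphs of the form $\psi_1(\xi_1)+\psi_2(\xi_2)$. We obtain them for every real-analytic graph whose Gaussian curvature vanishes somewhere but not identically. No convexity, homogeneity or additive structure is assumed. The critical line is included, and at most one pair of exponents in this range is left undecided. If the surface has a degenerate point other than a fold, we settle all exponents $s<p$.

## 1 Introduction

Let $\sigma$ be the surface measure on a compact piece of surface in $\mathbb R^3$. In adjoint form, Stein's restriction problem asks when
$$\|\widehat{f\,d\sigma}\|_{L^p(\mathbb R^3)}\le C\|f\|_{L^s(\sigma)}.$$
For non-vanishing Gaussian curvature the expected range is $p>3$, $p\ge2s'$. The bilinear method reached $p>10/3$ for positive curvature [TVV98], [T03]. Recent preprints reach $p>3$ in that case [O26] and for the hyperbolic paraboloid [Te26], and $p>22/7$ for negative curvature [GLX26], [CS26].

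When the curvature vanishes, Ikromov and Müller [IM16] solved the case $s=2$ for all analytic surfaces. Sharp results for general $s$ have required surfaces of a special form. Improving on [FU09], Buschenhenke, Müller and Vargas [BMV17] treated sums $\psi_1(\xi_1)+\psi_2(\xi_2)$ with $\psi_i''(t)\sim t^{m_i-2}$, for $p>10/3$. They noted that their proof does not cover even small perturbations. Other results concern surfaces of revolution [St17] or further additive phases [SS21], [J26].

This article treats general analytic surfaces.

### 1.1 The adjoint setting and the main result

Let $U\subset\mathbb R^2$ be open, bounded, convex and semianalytic, for instance a disc or a rectangle. Let $\phi$ be real-analytic near $\overline U$. **We assume that $H=\det D^2\phi$ has a zero in $\overline U$ and does not vanish identically.** Surface and Lebesgue measure are comparable, so we study
$$\mathcal R^*f(x)=\int_Uf(\xi)\,e^{-ix\cdot(\xi,\phi(\xi))}\,d\xi.$$

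A *box* is any parallelepiped in $\mathbb R^3$. For $F\subset U$, let $v(F)$ be the infimum of the volumes of the boxes containing the graph of $\phi$ over $F$. The *Knapp condition* at $(s,p)$ requires that
$$n^{1/p-1/s}\mu^{1/s'}\le CV^{1/p}\tag{K}$$
whenever $F_1,\dots,F_n\subset U$ are disjoint, $|F_i|=\mu$ and $v(F_i)\le V$.

Let $\Pi\subset[0,1]^2$ be the closure of the convex set of points $(1/s,1/p)$ satisfying (K). Let $\Pi^\circ$ be its interior relative to $[0,1]^2$. Put
$$\beta=\inf\{b:\ |F|^b\le C_b\,v(F)\ \text{for all }F\subset U\}.$$
Then $p\ge\beta s'$ on $\Pi$, and this inequality describes $\Pi$ where $s\le p$. The *critical edge* $\Pi\cap\{p=\beta s'\}$ joins $(1,0)$ to a point $(1/s_0,1/p_0)$ with $\beta\le p_0\le\beta+1$.

**Theorem 1.1.** *Let $10/3<p<\infty$ and $1\le s\le\infty$. In this range, $\Pi$ is defined by finitely many linear inequalities, and the following hold.*

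*(i) If $(1/s,1/p)\in\Pi^\circ$, then $\mathcal R^*:L^s\to L^p$ is bounded.*

*(ii) Let $p=\beta s'>p_0$. If $s\le p$, then $\mathcal R^*:L^s\to L^p$ is bounded. If $s<p$, or if (K) holds at some point of the critical edge strictly above the diagonal, then $\mathcal R^*:L^{s,t}\to L^{p,t}$ is bounded for $1\le t\le\infty$.*

*(iii) No other $L^s\to L^p$ estimate holds, with the possible exception of $s=p=p_0$ when $s_0=p_0$.*

If $s<p$ and $p\ge\beta s'$, then $p>\beta+1$. This gives:

**Corollary 1.2.** *Let $\beta\ge7/3$ and $1\le s<p<\infty$. Then $\mathcal R^*:L^s\to L^p$ is bounded if and only if $p\ge\beta s'$.*

**Remarks 1.3.**

(i) Call a zero of $H$ a *fold* if $D^2\phi$ has rank one there and the third derivative along its kernel is nonzero. Any other zero in $U$ forces $\beta\ge7/3$. To see this, use boxes of size $\delta^2\times\delta\times\delta^4$ in rank one, and $\delta\times\delta\times\delta^3$ in rank zero. If $\beta>10/3$, the theorem covers all of $\Pi$.

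(ii) For $\xi_1^{m_1}+\xi_2^{m_2}$ on the unit square, $\beta=1+m_1m_2/(m_1+m_2)$. The additional necessary condition discovered in [BMV17] is a second side of $\Pi$. For general $\phi$, the case $s=2$ gives another proof of the endpoint estimate of [IM16] for the surfaces considered here.

(iii) We do not obtain the range $3<p\le10/3$, nor do we treat the non-analytic phases of [BMV17]. The number $10/3$ enters only through Proposition 3.2. Extending that proposition to $p>p_*$, for some $p_*\ge3$, would extend the theorem to the same range.

### 1.2 Necessary conditions

For a box $P$, let $P^*$ be a dual box, so $|P^*|\sim|P|^{-1}$. If $P$ contains the graph over $F$, then $|\mathcal R^*1_F|\gtrsim|F|$ on $cP^*$. Modulating a function translates its extension. Moving the extensions of the $1_{F_i}$ far apart therefore shows that boundedness implies (K).

### 1.3 The strategy and the tools

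We cut $U$ into curved rectangles on which $H$ has constant size, using Puiseux roots as in [PS97]. Their geometry is described by three scales. They take the place of the long rectangles of [BMV17] and [SS21].

On each of them we normalize the image of the gradient map. A compactness argument then verifies the hypotheses of a bilinear theorem of Candy for enough pairs to run the broad–narrow argument of [BG11]. The Whitney decomposition of [TVV98] removes the resulting loss and gives a refined estimate in the spirit of [MVV99].

To sum the rectangles on the critical edge, we show that nearly extremal functions concentrate on few boxes, whose shapes vary between rectangles. This use of near-extremizers follows an idea of [St19].

Implicit constants and $c,C>0$ may depend on $\phi$, $U$ and the exponents. We freely make affine changes of $\xi$, multiply $\phi$ by constants, and add affine functions to $\phi$. We use four known results.

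**(A)** For a smooth phase with $H\ne0$ on a closed square, the extension operator maps $L^2$ to $L^4$ (Stein–Tomas). It maps $L^s$ to $L^p$ if $p>10/3$ and $p>2s'$ [TVV98], [T03], [GLX26].

**(B)** For a compact smooth curve in $\mathbb R^3$ with $\det(\gamma',\gamma'',\gamma''')\neq0$, the extension operator maps $L^s$ to $L^p$ if $p=6s'>7$ [D85].

Both bounds are uniform over $C^\infty$-compact families, by Lemma 6.2.

**(C)** [C19, Theorem 1.4] Let $5/3<r\le2$, and let $\Omega_1,\Omega_2\subset\mathbb R^2$ be open. Assume the following for $\{i,j\}=\{1,2\}$ and some $w,\mathcal H>0$ with $w\mathcal H\lesssim1$.

- On $\Omega_i$, the map $\nabla\phi$ is $O(\mathcal H)$-Lipschitz, $\sup|D^2\phi|\sim\mathcal H$, and $|\nabla^m\phi|\lesssim\mathcal Hw^{2-m}$ for $3\le m\le10$.
- $|\nabla\phi(\eta)-\nabla\phi(\zeta)|\sim1$ for $\eta\in\Omega_i$ and $\zeta\in\Omega_j$.
- Every curve $\Sigma=\{\eta\in\Omega_i\cap(a-\Omega_j):\phi(\eta)+\phi(a-\eta)=t\}$ has length $O(w)$. For $\eta,\eta'\in\Sigma$ and $\zeta\in\Omega_j$,
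$$|(\nabla\phi(\eta)-\nabla\phi(\eta'))\wedge(\nabla\phi(\eta)-\nabla\phi(\zeta))|\gtrsim\mathcal H|\eta-\eta'|.$$

If the $cw$-neighbourhood of $\operatorname{supp}f_i$ lies in $\Omega_i$, then
$$\|\mathcal R^*f_1\,\mathcal R^*f_2\|_r\lesssim w^{3-5/r}\mathcal H^{1-2/r}\|f_1\|_2\|f_2\|_2.$$

**(D)** The members of a globally subanalytic family have boundedly many components. Two points of a component can be joined within it by boundedly many arcs. Each arc is a graph over a coordinate interval, with monotone derivatives bounded by $1$. This follows from uniform cell decomposition [DM96].

## 2 Decomposition and scaling

### 2.1 Dyadic pieces

Move a point of $\overline U$ to the origin and consider $\xi_1>0$. Take $H$, $\partial_2^2\phi$, $\xi_2$ and the analytic functions whose signs define $U$ near $0$, omitting any that vanish identically. By the theorems of Weierstrass and Puiseux, each is a product of a unit, a power of $\xi_1$, and factors $\xi_2-\rho(\xi_1)$. Here $\rho$ is a convergent series in $\xi_1^{1/n}$.

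Let $\psi$ be one of the real parts $\operatorname{Re}\rho$, and let $\psi+D$ be the next larger one. If there is none, let $D$ be a small constant. Put $x=\xi_1$, $y=\xi_2-\psi(\xi_1)$ and
$$W_\vartheta=\{0<x<\vartheta\varepsilon_1,\ 0<y<\vartheta D(x)\}.$$
Up to a null set, $U$ is covered by finitely many wedges $W_{1/2}$ of this form or its reflections, each with $W_1\subset U$. On $W_{7/8}$ we have $|\xi_2-\rho|\sim y+|\psi-\rho|$ for every root $\rho$.

Fix $\varrho>1$ close to $1$, and then take the wedges sufficiently small. A *piece* is a set
$$Q=\{x_0\le x\le\varrho x_0,\ y_0\le y\le\varrho y_0\}$$
that meets $W_{3/4}$. Its concentric triple $3Q$ in the coordinates $(x,y)$ lies in $W_{7/8}$. Hence $H$ and $\partial_2^2\phi$ have *constant size* on $3Q$: the supremum and infimum of their moduli are comparable.

Call $Q$ *dyadic* if it meets $W_{1/2}$ and $(x_0,y_0)=(\varrho^{-j_1},\varrho^{-j_2})$ with $j\in\mathbb Z^2$. Then $3Q\subset W_{3/4}$. For each wedge, the set of indices $j$ is at bounded Hausdorff distance from a closed rational cone in the first quadrant. Write $\|G\|=\sup_{3Q}|G|$.

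**Lemma 2.1.** *Let $G\not\equiv0$ be a fixed convergent series in $x^{1/n}$ and $y$, multiplied by a rational power of $x$.*

*(a) $\|G\|$ is comparable to the maximum of finitely many fixed monomials $x_0^ay_0^b$. The upper bound also holds for complex $x,y$ with $|x/x_0-1|,\,|y/y_0-1|\le1/2$.*

*(b) $\|G\|\lesssim\inf_{3Q}|G|+\|y\partial_yG\|$.*

*Proof.* The series has finitely many exponents that are minimal in the componentwise order. Thus $G=\sum x^ay^b(c_{ab}+o(1))$, summed over these. Distinct monomials are linearly independent, which gives (a).

By (a), the terms involving $y$ contribute $O(\|y\partial_yG\|)$. The remaining part $G(x,0)$ has constant size. This gives (b). ∎

### 2.2 Rescaling a piece

A diagonal rescaling and a translation turn $Q$ into the image of $[0,1]^2$ under the chart $\xi(X,Y)=(X,\chi(X)+Y)$. For this and any other chart, write $g=\nabla\phi\circ\xi$ and
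$$L=\xi_X\cdot g_X,\qquad M=\xi_X\cdot g_Y=\xi_Y\cdot g_X,\qquad N=\xi_Y\cdot g_Y.$$
With $\Phi=\phi\circ\xi$ and $q=\Phi_Y$, the present chart has
$$L=\Phi_{XX}-\chi''q,\quad M=q_X,\quad N=q_Y,\quad H=LN-M^2,$$
$$L_Y=M_X-\chi''N,\qquad M_Y=N_X.\tag{2.1}$$
The curves $Y=\text{const}$ on the surface have torsion determinant
$$\tau=\chi''\Phi_{XXX}-\chi'''\Phi_{XX}=(\chi'')^2M+\chi''L_X-\chi'''L.\tag{2.2}$$
Lemma 2.1 applies to $\chi'',L,M,N,H,\tau$. In particular, their derivatives are bounded by their own suprema. Define
$$k=1+\|\chi''\|,\qquad\Lambda=\|L\|+k^{1/2}\|M\|+k\|N\|,\qquad T=\|\tau\|,$$
$$\ell_0=\|H\|^{1/2}/\Lambda,\qquad\ell_1=\min\{1,(\Lambda/T)^{1/3}\}.$$
Since $\|H\|\lesssim\Lambda^2/k$ and $T\lesssim k^{3/2}\Lambda$, we have $\ell_0\lesssim k^{-1/2}\lesssim\ell_1$. If $k\ge2$, then $|\chi''|\sim k$.

**Lemma 2.2.** *The following hold throughout $3Q$.*

*(a) $|L|+k^{1/2}|M|+k|N|\sim\Lambda$.*

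*(b) If $\|M\|\ge C\Lambda/k$, then $|M|\sim\|M\|$.*

*(c) If $k\ge2$ and $k^{1/2}\|M\|\le c\Lambda$, then $|L|\sim\Lambda$.*

*(d) If $T\ge C\Lambda$, then $|\tau|\sim T$.*

*Proof.* The function $N$ has constant size. By (2.1) and Lemma 2.1(b),
$$\|M\|\lesssim|M|+\|N\|,\qquad\|L\|\lesssim|L|+\|M\|+k\|N\|.$$
This proves (a) and (b).

In (c), (2.1) gives $k\|N\|\lesssim\|L\|+\|M\|$, so $\|L\|\sim\Lambda$. If $k\|N\|\ll\Lambda$, apply (a). Otherwise $|N|\sim\Lambda/k$, and $\|H\|\sim\Lambda^2/k$ when $c$ is small. As $H$ has constant size, $|L|=|H+M^2|/|N|\sim\Lambda$.

In (d), $k$ is large, and (2.2) gives $k\|M\|\lesssim T/k+\Lambda\ll T$. Since $\tau_Y=\chi''M_{XX}-\chi'''M_X=O(k\|M\|)$, Lemma 2.1(b) applies. ∎

### 2.3 Ribbons and cells

We call $Q$, with this chart, a *curved ribbon*. Its *cells* are the sets $\{X\in I\}$, where $I$ is an interval of length $\ell\gtrsim k^{-1/2}$. Cells of length $\sim k^{-1/2}$ are *blocks*.

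Given a block, shear so that $\chi'$ vanishes at one of its points. Then dilate $\xi_1$ by $k^{1/2}$ and divide $\phi$ by $\Lambda/k$. The block now has unit size, and
$$|D^2\phi|\sim1,\qquad|H|\sim\varkappa^2,\qquad\varkappa:=k^{1/2}\ell_0.$$
The upper bounds persist on a complex neighbourhood of unit size.

Cover the block by boundedly many small subsets of $3Q$ on each of which, after a rotation, $|\partial_1^2\phi|\sim1$. We choose them so that $(X,Y)=(\partial_1\phi,\xi_2)$ are coordinates ranging over a square of side $\sim1$. These sets are the *straight ribbons*. In their charts $g=(X,q)$, with
$$|\partial_X\xi_1|=|L|\sim1,\qquad M=0,\qquad|q_Y|=|N|\sim\varkappa^2,\qquad\partial_Y\xi_1=-q_X.\tag{2.3}$$
Their cells are the sets $\{X\in I\}$ with $|I|\gtrsim\varkappa$. Cells of length $\sim\varkappa$ are *atoms*.

By (2.3), $\partial_Y^2\xi_1=O(\varkappa^2)$. So a straight cell of length $\ell$ contains, and is contained in, parallelograms of size $\sim\ell\times1$.

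In the original coordinates, put $m_0=\ell_0|Q|$, $m_1=\ell_1|Q|$, and
$$V(\ell|Q|)=|Q|\,(\Lambda\ell^3+T\ell^6),\qquad\ell>0.$$
Under affine changes, $m_0$ and $m_1$ transform as areas and $V$ as a volume. Atoms have measure $\sim m_0$, and $V(m_0)\sim|H|^{1/2}m_0^2$. For $m_0\lesssim\mu\le|Q|$ there are $\gtrsim|Q|/\mu$ disjoint cells of measure $\sim\mu$.

**Lemma 2.3.** *The graph over a cell $\omega$ lies in a box $P_\omega$ of volume $\sim V(|\omega|)$.*

*Proof.* Take a straight cell of length $\ell$ containing $(X_0,Y_0)$. By (2.3), the function $\phi-X_0\xi_1-q(X_0,Y_0)\xi_2$ varies by $O(\varkappa^2)$ along $X=X_0$, and by $O(\ell^2)$ across the cell. This gives volume $O(\ell^3)$, which scales back to the claim.

For a curved cell that is not a block, we may assume $k\ge2$. The function $a=\Phi_{XX}/\chi''=q+L/\chi''$ satisfies $a_X=\tau/(\chi'')^2$. Subtract a multiple of $\xi_2$ from $\phi$ so that $a(X_0,0)=0$ for some $X_0\in I$. On the cell,
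$$|\Phi_{XX}(X,0)|\lesssim\ell T/k,\qquad|q|\lesssim\ell T/k^2+\Lambda/k.\tag{2.4}$$
Thus $\Phi$ is within $O((\ell^3T+\Lambda)/k)$ of an affine function of $X$. The cell lies in a parallelogram of area $O(k\ell^3)$, and the claim follows. ∎

The first part also shows that an atom rescales to a set of unit size on which $\phi=O(1)$ and $|H|\sim1$. By Lemma 6.1, all derivatives of $\phi$ are then bounded. Hence (A) applies uniformly to atoms.

### 2.4 Consequences of the Knapp condition

With maxima over $\mu\in\{m_0,m_1,|Q|\}$, define
$$K_Q(b)=\max\frac{\mu^b}{V(\mu)},\qquad\mathcal A_Q(s,p)=\max\Big(\frac{|Q|}{\mu}\Big)^{(1/p-1/s)_+}\frac{\mu^{1/s'}}{V(\mu)^{1/p}}.$$
Allowing all intermediate $\mu$ changes these only by constants. By Lemma 2.3, (K) implies $\mathcal A_Q\lesssim1$. By Section 1.2, the norm of $\mathcal R^*:L^s(3Q)\to L^p$ is $\gtrsim\mathcal A_Q$.

By Lemma 2.1(a), the index cones split into finitely many two-dimensional rational cones with the following property. On each of them, $\log\mu$ and $\log V(\mu)$ are linear in $j$ up to $O(1)$, for all three values of $\mu$. The sign of a linear function on such a cone is decided on its edges. Evaluating on the edges gives finitely many functions
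$$\lambda_\nu(s,p)=n_\nu(1/p-1/s)_+-a_\nu/s'+c_\nu/p,\qquad0\le n_\nu<a_\nu,\tag{2.5}$$
such that:

- **(P1)** $\sup_Q\mathcal A_Q<\infty$ if and only if all $\lambda_\nu\le0$.
- **(P2)** If all $\lambda_\nu<0$, then $\mathcal A_Q\lesssim|Q|^c$.
- **(P3)** If some $\lambda_\nu\ge0$, then $\mathcal A_Q\gtrsim1$ for infinitely many pieces with disjoint triples.

By (P1), $\mathcal A_Q\lesssim1$ on the whole closed set $\Pi$. In particular $K_Q(\beta)\lesssim1$; the finiteness of $\beta$ follows from Corollary 4.2.

Also $K_Q(2)\gtrsim|H|^{-1/2}$ is unbounded, because $H$ has a zero in $\overline U$. So $\sup_QK_Q(b)<\infty$ implies $b>2$. In particular $\beta>2$.

**Lemma 2.4.** *$|Q|^\beta/V(|Q|)\lesssim\ell_1^c$.*

*Proof.* We may assume that $\ell_1$ is small. By (2.4) with $\ell=1$, we have $|q|\lesssim\ell_1^2T/k$ on $Q$. For one choice of sign and $t\le ck$, the set
$$Q_t=\{1/3\le X\le2/3,\ 0\le\pm(Y-1/2)\le t\}$$
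lies in the convex hull of $Q$, hence in $U$.

By Lemma 6.1, doubling $t$ multiplies $\sup_{Q_t}|q|$ by at most a constant. So $|q|\lesssim t^C\ell_1^2T/k$ on $Q_t$. For $t=\ell_1^{-c}$, it follows that $\Phi$ remains within $O(T/k)$ of an affine function on $Q_t$.

Thus $v(Q_t)\lesssim V(|Q|)$, while $|Q_t|\sim t|Q|$. This proves the inequality with any $b>\beta$ in place of $\beta$, and with $c$ independent of $b$. On the edges of the cones this is a closed condition on $b$. ∎

## 3 Bilinear theory

Write $u=\mathcal R^*f$. In a ribbon, let $f_I$ be the restriction of $f$ to $\{X\in I\}$, and let $u_I=\mathcal R^*f_I$.

### 3.1 An estimate in $L^2$

**Lemma 3.1.** *Let $I,I'$ have length $\ell$ and distance $\sim\ell$, and let their cells have measure $\sim\mu$. In a curved ribbon assume $C_0k^{-1/2}\le\ell\le c_0$, with $C_0$ large and $c_0$ small. Then, in the normalization of Section 2.2,*
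$$\|u_Iu_{I'}\|_2^2\lesssim(\Lambda\mu)^{-1}\|f_I\|_2^2\|f_{I'}\|_2^2.$$
*The same holds if $I=I'$ defines an atom.*

*Proof.* For atoms this is (A).

Otherwise let $\Gamma$ parametrize the surface. By Plancherel and Cauchy–Schwarz, it suffices to bound the density of the push-forward of $dz\,dz'$ under $\Gamma(z)+\Gamma(z')$, where $z=(X,Y)$ and $z'=(X',Y')$. Freezing $Y$ or $Y'$ leaves a map of three variables. By (D), it has boundedly many regular preimages of each point. So it suffices to bound the larger of the two Jacobians from below.

In a straight ribbon they are $\sim|X-X'|\sim\ell$. This gives the claim after scaling back.

In a curved ribbon they are, up to sign,
$$J=(1,\chi'(X))\cdot(g(z')-g(z)),\qquad J'=(1,\chi'(X'))\cdot(g(z')-g(z)).$$
Suppose first that $k\ell\|M\|\ge C_1\Lambda$, with $C_1$ large. By Lemma 2.2(b), $|q(z')-q(z)|\sim\ell\|M\|$. Hence $|J'-J|\sim k\ell^2\|M\|\gtrsim\Lambda\ell$.

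Otherwise $|L|\sim\Lambda$ by Lemma 2.2(c), provided $C_0\gg C_1$. Put $\zeta(t)=\chi'(X)+\chi'(X')-2\chi'(t)$. Along any path from $z$ to $z'$,
$$J+J'=\int2(L\,dX+M\,dY)+\zeta\,(M\,dX+N\,dY).$$
Choose a path that is horizontal except for one vertical segment at the zero of $\zeta$. We have $\zeta=O(k\ell)$ and $\int_X^{X'}\zeta=O(k\ell^3)$. Also, $M$ varies by $O(\ell\|M\|+\|N\|)$ along the path. Therefore
$$J+J'=2\int L\,dX+O\big(\|M\|+k\ell^3\|M\|+k\ell^2\|N\|\big).$$
The error is $O(C_1(C_0^{-2}+c_0)\Lambda\ell)$, so $|J+J'|\gtrsim\Lambda\ell$. ∎

### 3.2 An estimate with a small loss

**Proposition 3.2.** *Let $10/3<p\le4$, $2<b\le p-1$, $s'=p/b$ and $\varepsilon>0$. Put $\mathsf A=m_0^b/V(m_0)$. If $f$ is supported in a cell of measure $\mu$, then*
$$\|u\|_p^p\lesssim(\mu/m_0)^\varepsilon\,\mathsf A\,\|f\|_s^p.$$

*Proof.* Note that $2<s\le p$.

**Step 1: reduction.** We claim that there is a constant $C$ with the following property. Every cell at least $C$ times longer than the minimal length in its ribbon has a partition into cells of relative lengths $\theta_i\in[1/C,1/2]$ such that
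$$\|u\|_p^p\le\tfrac12\sum_i\theta_i^{-\varepsilon}\|u_i\|_p^p+C\mathsf A\|f\|_s^p.\tag{3.1}$$
Since $\sum\|f_i\|_s^p\le\|f\|_s^p$, the proposition then follows by induction on the length. For straight ribbons the induction starts with (A) on atoms. For curved ribbons it starts with blocks, which are covered by boundedly many straight ribbons.

Suppose the claim fails with $C=n$ for a cell $\omega_n$, for every $n$. We pass to subsequences freely and suppress $n$.

**Step 2: normalization.** Reparametrize the cell by $[0,1]^2$. In the curved case, replace $k,\Lambda$ by $k\ell^2,\Lambda\ell^2$, so that $k\to\infty$. In the straight case, put $\Lambda=\sup|L|$.

Since $H\neq0$, the functions $1,g_1,g_2$ are linearly independent. A linear change of $\xi$ and the addition of a linear function to $\phi$ make them orthonormal in $L^2([0,1]^2)$. Then dilate $\xi$ and $\phi$ by a common factor so that $\sup|D\xi|=1$. Let $w\sim|\det D\xi|$ and $h\sim|H|$ on the cell. In these coordinates
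$$\mu\sim w,\qquad m_0\sim w^2h^{1/2}/\Lambda,\qquad\mathsf A\sim m_0^{b-2}h^{-1/2}.\tag{3.2}$$

By Lemma 6.1, we may assume that $D\xi$, $g$ and $H/h$ converge on a complex neighbourhood of the square. For a straight cell, apply the lemma on the surrounding parallelogram. By (2.3), the transition maps are uniformly bounded and holomorphic, with Jacobian $\sim1$. We also assume that $h$ converges in $[0,\infty]$.

In the curved case, $\xi_{XX}$ is a multiple of the constant vector $\xi_Y$, with a factor of size $k$. Hence $\xi_Y,M,N=O(1/k)$ and $\Lambda\lesssim1$. If the limit of $L$ is not identically zero, then $k^{1/2}M=o(\Lambda)$, and Lemma 2.2(b),(c) gives $|L|\sim1$.

In the straight case, (2.3) gives
$$\sup_{z,z'}|D\xi(z)^{t}(g(z')-g(z))|\sim\Lambda.$$
This relation is affinely invariant, and its left side is now $\sim1$. So $|L|\sim\Lambda\sim1$, $M=0$ and $N\to0$.

In both cases, $M=N=0$ in the limit.

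**Step 3: good pairs.** For the limit maps, put $\theta=X'-X$,
$$e=(g(z')-g(z))^\perp,\qquad J=\xi_X(z)\cdot(g(z')-g(z)).$$
Let $\mathbf H=D^2\phi\circ\xi$. We find a finite set $Z$ and numbers $\mathcal H\gtrsim1+h$ such that $\mathbf H/\mathcal H$ converges holomorphically to some $\mathbf H_\infty$ near each point with $X\notin Z$. Moreover,
$$J\ne0,\qquad\mathbf H_\infty(z)(e,e)\ne0\tag{3.3}$$
for all $Y,Y'$ and all sufficiently small $\theta\neq0$, locally uniformly in $X\notin Z$.

*Case 1: the limit of $L$ has no zeros.* Put $\mathcal H=1+h$. Since $\mathbf H\xi_X=g_X$, every vector $a$ satisfies
$$L\,\mathbf H(a,a)=(g_X\cdot a)^2+H\,(\xi_X\wedge a)^2.\tag{3.4}$$
This gives the convergence of $\mathbf H/\mathcal H$.

We have $w^2h\sim|LN-M^2|\to0$. If $h$ is bounded, then $\det Dg\to0$, and $M=0\ne L$ forces $g_Y=0$ in the limit. If $h\to\infty$, then $w\to0$, and likewise $\xi_Y=0$. Either way $J$ vanishes at $\theta=0$, and $|J|\sim|\theta|$.

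Take $a=e$ in (3.4), so that the last term is $HJ^2$. If $h\to\infty$, only this term survives division by $\mathcal H$. If $h$ is bounded, then
$$g_X\cdot e=\pm\tfrac12(g'\wedge g'')\theta^2+O(\theta^3).$$
So the last term dominates when $\lim h>0$. When $\lim h=0$, let $Z$ be the zero set of $g'\wedge g''$. It is finite because $1,g_1,g_2$ are independent. In all three situations (3.3) follows.

*Case 2: the limit of $L$ is zero.* The cells are curved, so $\xi=\xi(X)$ and $\xi'\cdot g_X=\xi'\cdot g_Y=0$. The direction of $\xi'$ is not constant, since $1,g_1,g_2$ are independent. Cross-differentiation gives $\xi''\cdot g_Y=0$, so $g_Y=0$.

Let $\mathbf n$ denote the constant unit vector $\xi_Y/|\xi_Y|$, and also its limit. Let $Z$ consist of the zeros of $g'$, $\xi'\wedge\xi''$ and $\xi'\wedge\mathbf n$. The function $\mathbf H(\mathbf n,\mathbf n)$ is a constant multiple of $N$, so it has constant size $h'$. Put $\mathcal H=1+h'$. Then
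$$\mathbf H(a_1\xi_X+a_2\mathbf n,\ a_1\xi_X+a_2\mathbf n)=a_1^2L+2a_1a_2\,g_X\cdot\mathbf n+a_2^2\,\mathbf H(\mathbf n,\mathbf n).$$
Together with Lemma 6.1, this gives the convergence of $\mathbf H/\mathcal H$ and the bound $h\lesssim\mathcal H$.

Off $Z$ we have $g'\cdot\mathbf n\ne0$ and $\xi'\cdot g''=-\xi''\cdot g'\ne0$. So $|J|\sim\theta^2$, and $e$ has coordinates $|a_1|\sim|\theta|$ and $|a_2|\sim\theta^2$. If $h'$ is bounded, the middle term dominates. If $h'\to\infty$, only the last term survives. This proves (3.3).

**Step 4: the bilinear estimate.** Suppose (3.3) holds for $(z_1,z_2)$ and for $(z_2,z_1)$. Near $\xi(z_i)$, choose orthonormal coordinates $\eta$ centred there, with first axis along $\xi_X(z_i)$. The curve $Y=Y_i$ is a graph $\eta_2=\chi_i(\eta_1)$ with bounded derivatives. For a small fixed $\rho$, put
$$\Omega_i=\{|\eta_1|<\rho,\ |\eta_2-\chi_i(\eta_1)|<\rho w\}.$$
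Since $|\xi_X|\sim1$ and $|\det D\xi|\sim w$, the preimage of $\Omega_i$ lies between two discs of radius $\sim\rho$ about $z_i$. Any $\eta,\eta'\in\Omega_i$ are joined in $\Omega_i$ by a path of length $O(|\eta-\eta'|)$.

For large $n$, the functions $\nabla\phi$ and $D^2\phi/\mathcal H$ are within $O(\rho)$ of $g(z_i)$ and $\mathbf H_\infty(z_i)$ on $\Omega_i$. From $(D\xi)^{-1}=O(1/w)$ we obtain $w\mathcal H\lesssim1$ and the derivative bounds in (C).

Let $\eta,\eta'\in\Sigma$. Integrating $\nabla\phi$ along paths in $\Omega_1$ and $\Omega_2$ shows that $\eta-\eta'$ makes an angle $O(\rho)$ with $\pm e$. Integrating $D^2\phi$ and using (3.3) then gives the wedge condition. Since $J\neq0$, the direction $e$ is transverse to the strip $\Omega_i$. So $\Sigma$ is a Lipschitz graph of diameter $O(w)$, and has length $O(w)$.

Thus (C) applies with $r=p/2$ to the parts $f_1,f_2$ of $f$ near $z_1,z_2$. With Hölder's inequality,
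$$\int|\mathcal R^*f_1\,\mathcal R^*f_2|^{p/2}\lesssim w^{p+b-5}\mathcal H^{p/2-2}\|f\|_s^p\lesssim\mathsf A\|f\|_s^p.\tag{3.5}$$
For the last inequality, (3.2) and $m_0\lesssim w$ give
$$\mathsf A\gtrsim w^{b+1-p}m_0^{p-3}h^{-1/2}\sim w^{p+b-5}h^{p/2-2}\Lambda^{3-p},$$
and we have $h\lesssim\mathcal H$ and $\Lambda\lesssim1$.

**Step 5: the partition.** Remove intervals of length at most $\delta$ around the points of $Z$. Divide the rest into finitely many intervals so short that (3.3) holds within each. Divide each of these into $K$ equal intervals. For such a group of $K$ intervals,
$$\Big|\sum u_I\Big|\le3\max|u_I|+K\max_{\operatorname{dist}(I,I')>0}|u_Iu_{I'}|^{1/2}.$$
By compactness, each product is a bounded sum of products estimated in (3.5). Hence, for large $n$,
$$\|u\|_p^p\le C_Z\sum_{I\text{ removed}}\|u_I\|_p^p+C_\delta\sum_{\text{other }I}\|u_I\|_p^p+C_{\delta,K}\,\mathsf A\|f\|_s^p.$$
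Choose first $\delta$ small and then $K$ large. This gives (3.1) with a constant independent of $n$, a contradiction. ∎

## 4 From bilinear to linear estimates

For $F\subset Q$, put
$$\gamma(F)=\sup_\omega\frac{|F\cap\omega|^2}{|F|\,|\omega|}\le1,$$
where $\omega$ runs over the cells of $Q$.

**Proposition 4.1.** *Let $p>10/3$, $2<b<p-1$ and $\varepsilon>0$. If $|f|\le1_F$ with $F\subset Q$, then*
$$\|u\|_p^p\lesssim\ell_1^{-\varepsilon}K_Q(b)\,\gamma(F)^c\,|F|^{p-b}.\tag{4.1}$$
*For $b<6$ one may take $\varepsilon=0$. Moreover,*
$$\|u\|_p^p\lesssim|F|^p/V(|F|)\qquad\text{if }p>7.\tag{4.2}$$

*Proof.* **The case $b\le3$.** Let $s'=p/b$ and $r=\min\{p/2,(p/2)'\}$. Our hypotheses give $2r>s$.

In each ribbon, use the Whitney decomposition of $u^2$ in the variable $X$, stopping at blocks or atoms. At scale $\ell$, the frequencies of the products $u_Iu_{I'}$ lie over planar strips or parallelograms whose doubles overlap boundedly. For curved ribbons this holds because $X=\xi_1$. For straight ribbons it follows from (2.3). So [TVV98, Lemma 6.1] gives
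$$\|u\|_p^2\lesssim\sum_\ell\Big(\sum_{I\sim I'}\|u_Iu_{I'}\|_{p/2}^r\Big)^{1/r}+\Big(\sum_{I\text{ minimal}}\|u_I\|_p^{2r}\Big)^{1/r}.$$
Apply this first to the curved ribbon, after cutting it into intervals of length $c_0$. Then apply it to the straight ribbons in each block. Minkowski's inequality gives
$$\|u\|_p^2\lesssim\sum_\mu\Big(\sum_{|\omega|\sim\mu}B_\omega(p)^{2r/p}\Big)^{1/r}.\tag{4.3}$$
Here $\mu\gtrsim m_0$ is dyadic, and the cells at each scale overlap boundedly. Each $B_\omega(p)=\int|u_Iu_{I'}|^{p/2}$ comes from a pair inside $\omega$ to which Lemma 3.1 applies.

Use units in which $m_0=V(m_0)=1$, so that $K_Q(b)\ge1$. Write $\alpha=|F\cap\omega|$. Lemma 3.1 gives $B_\omega(4)\lesssim\alpha^2/\mu$. We claim that
$$B_\omega(p)\lesssim\alpha^{p-b}(\alpha/\mu)^c.\tag{4.4}$$
For $p\ge4$ this follows from $\|u_Iu_{I'}\|_\infty\le\alpha^2$, with $c=b-2$.

For $p<4$, choose a small $\vartheta>0$ and write
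$$p=(1-\vartheta)\tilde p+4\vartheta,\qquad b=(1-\vartheta)\tilde b+\tfrac52\vartheta.$$
Proposition 3.2 gives $B_\omega(\tilde p)\lesssim\mu^{\vartheta/2}\alpha^{\tilde p-\tilde b}$. Hölder's inequality yields (4.4) with $c=\vartheta/2$.

Since $2r>s$ and $\sum_\omega\alpha\lesssim|F|$, the term of (4.3) at scale $\mu$ is
$$\lesssim|F|^{2/s}\min\{\gamma(F),\ \mu/|F|,\ |F|/\mu\}^c.$$
Summing over $\mu$ proves (4.1).

**The case $b>3$.** Use the normalization of Section 2.2. The case $b=3$ says
$$\|u\|_p^p\lesssim\Lambda^{-1}\gamma(F)^c|F|^{p-3},\qquad p>4.\tag{4.5}$$
If $|F|\lesssim\ell_1$, this already implies (4.1) and (4.2).

Otherwise $T\ge C\Lambda$, so $|\tau|\sim T$. For fixed $Y$, subtract a multiple of $\xi_2$ from $\phi$ as in Lemma 2.3. The curve $(X,\chi/k,k\Phi/T)$ then has bounded derivatives of order at least two, and torsion determinant $\sim1$. By (B), followed by Minkowski's and Hölder's inequalities in $Y$,
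$$\|u\|_p^p\lesssim T^{-1}|F|^{p-6},\qquad p>7.$$
This proves (4.2).

Define $\vartheta$ by $3+3\vartheta=b$ if $b<6$, and by $3+3\vartheta=6-\varepsilon$ otherwise. Then $p>4+3\vartheta$. Hölder's inequality between the last estimate and (4.5) gives
$$\|u\|_p^p\lesssim\gamma(F)^c\,|F|^p\,V(\ell_1)^{-1}(\ell_1/|F|)^{3+3\vartheta}.$$
For $b<6$ this implies (4.1). For $b\ge6$ it is at most $C\gamma(F)^c\ell_1^{-\varepsilon}T^{-1}|F|^{p-b}$, which again suffices. ∎

**Corollary 4.2.** *If $p>10/3$ and all $\lambda_\nu(s,p)<0$, then $\mathcal R^*:L^s\to L^p$ is bounded.*

*Proof.* Take $\tilde s$ slightly below $\min\{s,p\}$, and put $b=p/\tilde s'$. Then $2<b<p-1$, by Section 2.4. Combine (4.1) with
$$\|f\|_{L^{\tilde s,1}(Q)}\lesssim|Q|^{1/\tilde s-1/s}\|f\|_s.$$
Since $m_0\gtrsim|Q|^C$, the norm on $L^s(Q)$ is $\lesssim_\varepsilon|Q|^{-\varepsilon}\mathcal A_Q$ for every $\varepsilon>0$. By (P2), this is summable over the dyadic pieces. ∎

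## 5 Dyadic summation on the critical edge

In Sections 5.1–5.3, let $p=\beta s'>\max\{p_0,10/3\}$.

If $p_0=\beta+1$, put $b=\beta$. Otherwise choose
$$\max\{2,p_0-1\}<b<\min\{\beta,p-1\}.$$
The bound $\mathcal A_Q(s_0,p_0)\lesssim1$ says that $(|Q|/\mu)^{\beta+1-p_0}\mu^\beta/V(\mu)\lesssim1$. Hence $|Q|^{\beta-b}K_Q(b)\lesssim K_Q(\beta)^c$. If $b\ge6$, the left side is also $\sim|Q|^\beta/V(|Q|)\lesssim\ell_1^c$, by Lemma 2.4. So (4.1) gives, for $|f|\le1_F$ and $F\subset Q$,
$$\|u\|_p^p\lesssim K_Q(\beta)^c\,\gamma(F)^c\,(|F|/|Q|)^{\beta-b}\,|F|^{p-\beta}\lesssim|F|^{p/s}.\tag{5.1}$$
By Section 1.2, it follows that
$$|F|^\beta\lesssim v(F)\quad\text{whenever $F$ lies in one piece.}\tag{5.2}$$

### 5.1 Concentration on few boxes

**Lemma 5.1.** *Let $|f|\le1_F$, $F\subset Q$ and $0<\delta\le1/2$. There is a union $E$ of at most $\delta^{-C}$ boxes such that*
$$\|u\|_{L^p(\mathbb R^3\setminus E)}\lesssim\delta|F|^{1/s}.$$
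*Each box is a translate of $P_\omega^*$ for a cell $\omega$ of $Q$ with*
$$\delta^C\le|\omega|/|F|\le\delta^{-C},\qquad|P_\omega|\le\delta^{-C}|\omega|^\beta.\tag{5.3}$$

*Proof.* Fix $\tilde p<p$ for which (5.1) also holds, and let $C_2$ be large.

If $V(|F|)>\delta^{-C_2}|F|^\beta$, take $E=\emptyset$. The estimate follows by Hölder's inequality from (5.1) at $\tilde p$ and (4.2) at a large exponent.

Otherwise, successively remove from $F$ its remaining part $F_i$ in a cell $\omega_i$, as long as this can be done with $|F_i|^2\ge\delta^{C_2}|F||\omega_i|$. There are at most $\delta^{-C_2}$ steps, and each $\omega_i$ satisfies (5.3). The remainder $F'$ has $\gamma(F')|F'|\le\delta^{C_2}|F|$. By (5.1), it contributes $O(\delta|F|^{1/s})$.

The function $u_i=\mathcal R^*(f1_{F_i})$ has frequencies in $P_{\omega_i}$. Tile space by translates $R$ of $P_{\omega_i}^*$. By the Plancherel–Pólya inequality,
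$$\sum_R\sup_R|u_i|^{\tilde p}\lesssim|P_{\omega_i}|\,\|u_i\|_{\tilde p}^{\tilde p}\lesssim\delta^{-C}|F|^{\tilde p}.$$
So $\{|u_i|>\eta|F|\}$ is covered by $O(\delta^{-C}\eta^{-\tilde p})$ tiles. Off these tiles, $\int|u_i|^p\lesssim\eta^{p-\tilde p}|F|^{p-\beta}$. Take $\eta$ to be a large power of $\delta$ and sum over $i$. ∎

### 5.2 Counting pieces with a given shape

**Lemma 5.2.** *Let $B$ be a box and $A\ge2$. At most $O(\log^2A)$ dyadic pieces have a cell $\omega$ with $|B|\le A|\omega|^\beta$ whose graph lies in a translate of $B$.*

*Proof.* Work in one wedge. A *patch* is a subset of $W_{3/4}$ contained in a piece, which is either a parallelogram or of the form $\{x\in I,\ y_0\le y\le\varrho y_0\}$. Patches form a globally subanalytic family. Each cell of a dyadic piece contains a patch of comparable area.

*Step 1.* Suppose the graphs over two patches $\omega,\omega'$ lie in a box $P$ with $|P|\le A\min(|\omega|,|\omega'|)^\beta$. We use $\approx$ and $\lessapprox$ to ignore factors $A^{O(1)}$. We claim that $x_0\approx x_0'$ and $y_0\approx y_0'$.

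By (5.2), $|\omega|\approx|\omega'|$ and $v(\omega)\approx v(\omega')\approx|P|$. Let $\Omega$ be the projection of $P$ to the $\xi$-plane. The convex hulls of $\omega$ and $\omega'$ then contain translates of $A^{-C}\Omega$.

So the projections of $\omega,\omega',\Omega$ to the $x$-axis have lengths $\approx\ell$, for some $\ell\lessapprox\min(x_0,x_0')$. It follows that $x_0\approx x_0'$.

If both patches are of the second kind, then $y_0\approx|\omega|/\ell\approx y_0'$.

Otherwise $|\Omega|\approx|\omega|\lessapprox\ell y_0$. Hence $|\xi_2-l(x)|\lessapprox y_0$ on $\Omega$ for some affine $l$, and $|\psi-l|\lessapprox y_0$ on the projection of $\omega$. Now $\psi''$ is either zero or comparable to a power of $x$. So $|\psi''|\ell^2\lessapprox y_0$ for $x\approx x_0$. Taylor's formula extends the bound on $\psi-l$ to the projection of $\omega'$. Thus $y_0'\lessapprox y_0$, and the claim follows by symmetry.

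*Step 2.* Let $\mathcal Z$ be the set of $a\in\mathbb R^3$ such that $a+B$ contains the graph over a patch of area at least $\mu:=c(|B|/A)^{1/\beta}$. Measure distances in coordinates that make $B$ a unit cube. The set $\mathcal Z$ belongs to a fixed globally subanalytic family, with parameters $B$ and $\mu$.

Suppose a component of $\mathcal Z$ has diameter at least $d\ge2$. By (D), it contains a graph over an interval of length $\sim d$ with bounded monotone derivatives. Some subarc of length $\sim d^{1/2}$ therefore stays within $O(1)$ of a line.

This yields $\gtrsim d^{1/2}$ disjoint patches whose graphs lie in a box of volume $O(d^{1/2}|B|)$. By Step 1, they are covered by $O(\log^2(Ad))$ pieces. Applying (5.2) in one of these pieces gives
$$\Big(\frac{d^{1/2}\mu}{\log^2(Ad)}\Big)^\beta\lesssim d^{1/2}|B|.$$
Since $\beta>1$, we get $d\le A^C$.

By (D), $\mathcal Z$ has boundedly many components. So all relevant graphs lie in boundedly many translates of $A^CB$. Another application of Step 1 finishes the proof. ∎

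### 5.3 Summation

**Proposition 5.3.** *For dyadic pieces $Q$, let $|f_Q|\le|F_Q|^{-1/s}1_{F_Q}$ with $F_Q\subset Q$. Then*
$$\Big\|\sum_Qc_Q\,\mathcal R^*f_Q\Big\|_p\lesssim\|c\|_{\ell^p}.$$

*Proof.* We may assume that the sum is finite. Let $E_Q^i$ be given by Lemma 5.1 with $\delta=2^{-i}$, and put $E_Q^0=\emptyset$. Fix $i\ge1$ and set
$$a_Q=|c_Q\mathcal R^*f_Q|\,1_{E_Q^i\setminus E_Q^{i-1}}.$$
It suffices to prove $\|\sum a_Q\|_p\lesssim i^22^{-i}\|c\|_{\ell^p}$ and to sum over $i$.

We have $\|a_Q\|_p\lesssim2^{-i}|c_Q|$. For every box $R$ of $E_Q^i$, (5.3) and $K_Q(\beta)\lesssim1$ give
$$a_Q^p\le|c_Q|^p|F_Q|^\beta\lesssim2^{Ci}|c_Q|^p/|R|.$$

Let $d(R,R')$ be the least integer $d\ge0$ such that each box lies in a translate of the $2^d$-fold dilate of the other. Comparing the boxes with simultaneously diagonalized ellipsoids shows that
$$|R\cap R'|\lesssim2^{-d(R,R')/2}(|R||R'|)^{1/2}.$$
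By duality and Lemma 5.2, only $O((d+i)^2)$ pieces $Q'$ have a box $R'$ of $E^i_{Q'}$ with $d(R,R')\le d$.

At a given point, select a box containing it for each nonzero $a_Q$. Group the terms by the distance of their box from the box of the largest term. For $d_0\ge i$, this gives
$$\sum_Qa_Q\lesssim d_0^2\max_Qa_Q+\sum_{d>d_0}d^2\max_{d(R,R')=d}(a_Qa_{Q'})^{1/2}1_{R\cap R'}.$$
The first term has $L^p$ norm $O(d_0^22^{-i}\|c\|_{\ell^p})$. The $p$-th power of the norm of the second maximum is at most
$$2^{Ci}2^{-d/2}\sum_{d(R,R')=d}|c_Qc_{Q'}|^{p/2}\lesssim2^{Ci}d^22^{-d/2}\|c\|_{\ell^p}^p.$$
Take $d_0$ to be a large multiple of $i$. ∎

### 5.4 Completion of the proof of Theorem 1.1

**Part (i).** By (P1), all $\lambda_\nu\le0$ on $\Pi$. Each $\lambda_\nu$ increases strictly with $1/s$, so all $\lambda_\nu<0$ at points of $\Pi^\circ$ with $p<\infty$. Conversely, for $p>10/3$, Corollary 4.2 shows that the points where all $\lambda_\nu<0$ lie in $\Pi^\circ$. This proves (i) and the description of $\Pi$.

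**Part (ii).** Elements of the unit ball of $L^{s,1}(Q)$ are bounded multiples of convex combinations of functions $f_Q$ as in Proposition 5.3. Hence $\mathcal R^*$ maps $\ell^p_Q(L^{s,1}(Q))$ to $L^p$ for all $p=\beta s'>\max\{p_0,10/3\}$.

Real interpolation along this segment [BL76, Theorem 5.6.2] replaces $L^{s,1}$ by $L^{s,p}$. For $s\le p$ this gives the $L^s\to L^p$ bound. For $s<p$, Marcinkiewicz interpolation then gives the Lorentz bounds.

Now suppose that (K) holds at a point of the edge strictly above the diagonal. Then $p_0<\beta+1$, so $b<\beta$. We claim that none of the nonpositive linear functions representing $\log(\mu^\beta/V(\mu))$ vanishes on a whole cone.

Indeed, on such a cone $\mathcal A_Q(s_0,p_0)\lesssim1$ would force $\mu\sim|Q|$. We would obtain $\gtrsim i$ disjoint sets of measure $\sim2^{-i}$ with $v\lesssim2^{-i\beta}$, which contradicts (K).

Consequently $\sum_{|Q|\sim2^{-i}}K_Q(\beta)^c\lesssim1$, uniformly in $i$. For $|f|\le1_F$, (5.1) gives
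$$\|\mathcal R^*(f1_Q)\|_p\lesssim K_Q(\beta)^c\min\{|F|/|Q|,\ |Q|/|F|\}^c\,|F|^{1/s}.$$
Summing over $Q$ gives restricted strong type on the whole open segment. Interpolation gives the Lorentz bounds.

**Part (iii).** Outside $\Pi$, the operator is unbounded by Section 1.2.

Let $s\le p$. If $p>\beta s'$, then all $\lambda_\nu<0$, by (2.5). If $p=\beta s'$, then $p\ge\beta+1\ge p_0$, and $p=p_0$ occurs only in the exceptional case. So (i) and (ii) cover all the other points of $\Pi$ with $s\le p$.

Finally, let $s>p$ and $(1/s,1/p)\notin\Pi^\circ$. Then some $\lambda_\nu\ge0$. By (P3), there are infinitely many disjointly supported $f_i$ with $\|f_i\|_s=1$ and $\|\mathcal R^*f_i\|_p\gtrsim1$. After suitable modulations, boundedness would give $n^{1/p}\lesssim n^{1/s}$ for all $n$. This is false. ∎

## 6 Appendix: two compactness lemmas

The first is a standard Bernstein property of analytic families; compare [RY97].

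**Lemma 6.1.** *Let $G(\lambda,z)$ be real-analytic near $\mathcal K\times[0,1]^2$, with $\mathcal K$ compact. Let $G_n=G(\lambda_n,\cdot)\not\equiv0$, with $\lambda_n\in\mathcal K$. Then a subsequence of $G_n/\sup_{[0,1]^2}|G_n|$ converges uniformly on a complex neighbourhood of the square.*

*Proof.* Assume $\lambda_n\to\lambda_0$, and fix $z_0$. The germs $\partial_z^\alpha G(\cdot,z_0)$ at $\lambda_0$ generate an ideal. By Noetherianity, it is generated by those with $|\alpha|\le d$, for some $d$. Krull's intersection theorem gives
$$G(\lambda,z)=\sum_{|\alpha|\le d}\partial_z^\alpha G(\lambda,z_0)\,G_\alpha(\lambda,z)$$
near $(\lambda_0,z_0)$, with analytic $G_\alpha$. So finitely many derivatives at $z_0$ control $G_n$ on a polydisc about $z_0$.

Cover the square by finitely many such polydiscs, and normalize $G_n$ by its supremum on their union. By Montel's theorem a subsequence converges, and the limit is nonzero by the previous sentence. It therefore cannot vanish on the whole square. ∎

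In particular, derivatives of $G(\lambda,\cdot)$ are uniformly controlled by its supremum on any fixed subrectangle.

We apply the lemma to linear combinations of $1,\xi_1,\xi_2,\phi,\partial_1\phi,\partial_2\phi,\partial_2^2\phi$ and $H$. These are composed with the natural charts of parallelograms, or of sets $\{x\in I,\ y\in I'\}$ with $I=[x_0,(1+t)x_0]$ and $0\le t\le1$. In the latter case the parameters are $x_0^{1/n}$, $t$, the endpoints of $I'$, and the normalized coefficients.

**Lemma 6.2.** *The bounds in (A) and (B) are uniform over $C^\infty$-compact families.*

*Proof.* Suppose the norms in (A) are unbounded along $\phi_n\to\phi$. By the triangle inequality, they are unbounded on every disc about some point. Rescale small discs about that point parabolically. We obtain phases arbitrarily close in $C^\infty$ to a fixed nondegenerate quadratic form, with arbitrarily large norm on the unit disc.

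Using affine symmetries of the quadric, transplant such phases to discs $D_i$ with disjoint doubles, and cut off each perturbation outside $2D_i$. Choose the $i$-th so that its perturbation has $C^{i+2}$ norm at most $c2^{-i}$ and its operator norm exceeds $i$. The resulting smooth surface contradicts (A).

For (B), use the moment curve in place of the quadric. ∎

## References

[BL76] J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.

[BG11] J. Bourgain, L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, *Geom. Funct. Anal.* 21 (2011), 1239–1295.

[BMV17] S. Buschenhenke, D. Müller, A. Vargas, A Fourier restriction theorem for a two-dimensional surface of finite type, *Anal. PDE* 10 (2017), 817–891.

[C19] T. Candy, Multi-scale bilinear restriction estimates for general phases, *Math. Ann.* 375 (2019); arXiv:1707.08944.

[CS26] S. Craig, B. Stovall, End-line Fourier restriction for hyperbolic surfaces in three dimensions, arXiv:2611.17553.

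[DM96] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996), 497–540.

[D85] S. W. Drury, Restrictions of Fourier transforms to curves, *Ann. Inst. Fourier* 35 (1985), 117–123.

[FU09] E. Ferreyra, M. Urciuolo, Fourier restriction estimates to mixed homogeneous surfaces, *J. Inequal. Pure Appl. Math.* 10 (2009), Article 35.

[GLX26] S. Guo, D. Liu, Y. Xi, Restriction estimates for surfaces with negative curvature in $\mathbb R^3$, arXiv:2606.16766.

[IM16] I. A. Ikromov, D. Müller, *Fourier Restriction for Hypersurfaces in Three Dimensions and Newton Polyhedra*, Ann. of Math. Studies 194, 2016.

[J26] K. Jin, Fourier restriction to hyperbolic rectangles and an application, arXiv:2608.09871.

[MVV99] A. Moyua, A. Vargas, L. Vega, Restriction theorems and maximal operators related to oscillatory integrals in $\mathbb R^3$, *Duke Math. J.* 96 (1999), 547–574.

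[O26] OpenAI, Diagonal Fourier extension for positively curved surfaces in three dimensions, preprint, 2026, github.com/openai/math.

[PS97] D. H. Phong, E. M. Stein, The Newton polyhedron and oscillatory integral operators, *Acta Math.* 179 (1997), 105–152.

[RY97] N. Roytwarf, Y. Yomdin, Bernstein classes, *Ann. Inst. Fourier* 47 (1997), 825–858.

[SS21] J. Schwend, B. Stovall, Fourier restriction above rectangles, arXiv:1911.11600.

[St17] B. Stovall, Linear and bilinear restriction to certain rotationally symmetric hypersurfaces, arXiv:1710.07683.

[St19] B. Stovall, Scale invariant Fourier restriction to a hyperbolic surface, arXiv:1710.07686.

[T03] T. Tao, A sharp bilinear restriction estimate for paraboloids, *Geom. Funct. Anal.* 13 (2003), 1359–1384.

[TVV98] T. Tao, A. Vargas, L. Vega, A bilinear approach to the restriction and Kakeya conjectures, *J. Amer. Math. Soc.* 11 (1998), 967–1000.

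[Te26] F. Temur, Fourier restriction for the hyperbolic paraboloid in three dimensions, arXiv:2612.41542.
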